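\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}
\title[Rigidity of H\"older proper mappings between balls]
{{\bf A minimum principle and rigidity of H\"older continuous proper mappings between balls}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathbb{U}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\de}{\partial}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{Lmm}{Lemma}[section]
\newtheorem{Prp}[Lmm]{Proposition}
\newtheorem{Teo}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}[Lmm]{Remark}

\begin{document}

\begin{abstract}
We prove that a proper holomorphic mapping from $\B^n$ to $\B^N$, with $2\le n\le N\le 2n-2$, is linear as soon as it is H\"older continuous with exponent larger than $1/2$ near one boundary point. For $N=2n-1$ the same assumption yields the classifications of Faran and of Huang and Ji. These conclusions were known for mappings of class $C^2$ up to the boundary. We view the boundary values as a contact mapping between Heisenberg groups and differentiate the contact equation by blow-up, since the derivative in the vertical direction is missing. This shows that the mapping is asymptotically isometric. A minimum principle for the least stretching of the differential then carries the information to the interior.
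\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By a classical theorem of H. Alexander, for $n\ge2$ the only proper holomorphic self-mappings of the unit ball $\B^n\subset\C^n$ are its automorphisms, \cite{Ale}. If the target is a larger ball $\B^N$, the simplest proper mapping is $x\mapsto(x,0)$. Two mappings are called {\em equivalent} if they differ by automorphisms of source and target, and those equivalent to $x\mapsto (x,0)$ are called {\em linear}. A nonlinear example with $N=2n-1$ is the Whitney mapping
\begin{equation}\label{whitney}
x\longmapsto(x_1,\dots,x_{n-1},\,x_nx_1,\dots,x_nx_n).
\end{equation}

Below this dimension, proper mappings that are regular enough at the boundary must be linear. S. Webster proved this for $N=n+1\ge4$ and mappings of class $C^3$, \cite{Web}, and J. Cima and T. Suffridge lowered the assumption to $C^2$, \cite{CS83}. The whole range $N\le 2n-2$ was treated by J. Faran for mappings that are holomorphic across the sphere, \cite{Far86}, and by X. Huang for mappings of class $C^2$, \cite{Hua}. For $N=2n-1$ and $n\ge3$, X. Huang and S. Ji showed that a proper mapping of class $C^2$ is linear or equivalent to \eqref{whitney}, \cite{HJ}. For $n=2$ and $N=3$, Faran found exactly four classes of $C^3$ mappings, \cite{Far82}, represented by
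\begin{equation}\label{faran}
(x_1,x_2,0),\quad (x_1,x_1x_2,x_2^2),\quad (x_1^2,\sqrt2\,x_1x_2,x_2^2),\quad (x_1^3,\sqrt3\,x_1x_2,x_2^3).
\end{equation}
Here too $C^2$ suffices, since F. Forstneri\v c proved that proper mappings of class $C^{N-n+1}$ are rational, \cite{For89}, and rational proper mappings are holomorphic across the sphere, \cite{CS90}.

Some regularity is necessary. Indeed, A. Dor and M. Hakim constructed nonlinear proper mappings from $\B^n$ to $\B^{n+1}$ that are continuous on the closed ball, \cite{Dor,Hak}. What happens between $C^0$ and $C^2$ is a long-standing problem, for whose background we refer to \cite{For93,HJ07}. To our knowledge, it has remained open even for $C^1$ mappings and $N=n+1$. The closest result we know is that of \cite{HPSSWZ}, which deals with H\"older exponents larger than $1/2$ under the additional assumption that the mapping has a large group of symmetries. The following theorem solves the problem for all these exponents.

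\begin{Teo}\label{main}
Let $2\le n\le N\le 2n-1$ and let $f:\B^n\to\B^N$ be a proper holomorphic mapping. Suppose that $f$ extends to a mapping of class $C^\alpha$, with $\alpha>1/2$, on a neighbourhood in $\overline{\B^n}$ of some point of the sphere.
\begin{enumerate}
\item If $N\le 2n-2$, then $f$ is linear.
\item If $N=2n-1$, then $f$ is rational. Hence it is linear or equivalent to \eqref{whitney} when $n\ge3$, and it is equivalent to one of the mappings \eqref{faran} when $n=2$.
\end{enumerate}
\end{Teo}

The exponent $1/2$ comes from the sub-Riemannian geometry of the sphere. After a Cayley transform, the sphere minus a point becomes the Heisenberg group
\[
\H^{n-1}=\{(z,w)\in\C^{n-1}\times\C:\ \Im w=|z|^2\},
\]
whose horizontal directions are described by the vector fields
\begin{equation}\label{Lk}
L_k=\de_{z_k}+2i\bar z_k\,\de_w,\qquad k=1,\dots,n-1,
\end{equation}
and their conjugates. A CR function of class $C^\alpha$ with $\alpha>1/2$ has continuous horizontal derivatives; we say that it is of class $C^1_H$. This is the only regularity that we use. In the range $N\le 2n-2$ our result is moreover purely local.

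\begin{Teo}\label{local}
Let $n\ge2$, $N\le 2n-2$ and let $M\subset\H^{n-1}$ be open and connected. Then every nonconstant CR mapping $f:M\to\H^{N-1}$ of class $C^1_H$ is the restriction of a linear mapping.
\end{Teo}

Let us describe the proof. Writing $f=(F,G)$, one differentiation of the identity $\Im G=|F|^2$ gives the {\em contact equation}
\begin{equation}\label{contact}
L_kG=2i\langle L_kF,F\rangle .
\end{equation}
The known proofs go on differentiating. Already the next step gives
\begin{equation}\label{levi}
\langle L_kF,L_jF\rangle=\lambda\,\delta_{jk},\qquad \lambda=\de_tG-2i\langle\de_tF,F\rangle,\qquad t=\Re w,
\end{equation}
and involves the vertical derivatives, which need not exist for us. We follow here the idea of V. Magnani, J. Mal\'y and S. Mongodi, \cite{MMM}. They differentiate the contact equation of a $W^{1,1}$ mapping by rescaling at a point, integrating the rescaled equation on circles and passing to the limit. In our case the integrals on circles give the first identity of \eqref{levi} and identify $\lambda$ as the vertical dilation of the blow-up. The convergence then spreads from the boundary to the interior. As a result, the {\em least stretching} $\mu_f$ of $df$, computed with the invariant metrics of the two balls, tends to $1$ at the boundary points where $\lambda>0$.

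At this stage we stop differentiating at the boundary. Our second ingredient is a {\em minimum principle} for $\mu_f$. If $v$ is the least stretched vector at an interior point, a count of dimensions provides a direction $e$ such that $d^2f(e,v)$ is tangent to the image. We show that $-\log\mu_f$ is subharmonic in this direction, in the sense of barriers. When $N\le 2n-2$, the direction $e$ can be found inside any complex hyperplane. Cutting the ball by a hyperplane close to the boundary, we get $\mu_f\ge1$, and linearity follows from the equality case of the Schwarz lemma.

When $N=2n-1$, the minimum principle only shows that certain determinants of first and second derivatives are bounded. They satisfy a reflection identity, which has to be differentiated once more although its terms have no derivatives at the boundary. We do this again in the spirit of \cite{MMM}, passing to the limit in rescaled increments on one dimensional slices. The outcome is that $f$ is rational.

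Several tools are borrowed from other works. The gain of regularity in the horizontal directions is due to E. M. Stein, \cite{Ste}, see also \cite{Rud}. The boundary part of Lemma~\ref{blowup} is an instance of the differentiability theory of \cite{Pan,Mag}, and rescaling holomorphic mappings at the boundary is the method of S. Pinchuk, \cite{Pin}. The minimum principle is a reversed form of the argument of the Ahlfors--Schwarz lemma. For $n=N=1$ its consequence in Theorem~\ref{asiso} is contained in a theorem of M. Heins, \cite{Hei}. The condition $N\le2n-1$ has a similar role in the rigidity theorems of S. Feder and of H.-D. Cao and N. Mok for immersions between compact complex space forms, \cite{Fed,CM}. The reflection determinants, and the passage from separate to joint rationality, are as in \cite{For89}.

We do not know whether the exponent $1/2$ can be lowered, and our method gives no information for $N\ge2n$. On the other hand, the minimum principle needs no boundary values at all, and as a byproduct it characterizes the linear mappings among the asymptotically isometric ones, see Theorem~\ref{asiso}.

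\section{Invariant metrics and horizontal derivatives}

This section fixes the notation and collects some known facts; those on the ball can be found in \cite{Rud}. We write $\langle x,y\rangle=\sum x_j\bar y_j$ and $x\cdot y=\sum x_jy_j$. The invariant metric of $\B^n$ is the complex Hessian of $-\log(1-|x|^2)$, namely
\begin{equation}\label{metric}
\|v\|_x^2=\frac{|v|^2}{1-|x|^2}+\frac{|\langle v,x\rangle|^2}{(1-|x|^2)^2}.
\end{equation}
The automorphisms of $\B^n$ are projective transformations, they are isometries and they act transitively. A {\em slice} is a nonempty intersection of $\B^n$ with a complex affine subspace. Every slice of dimension $d$ is carried onto $\B^d\times\{0\}$ by an automorphism.

If $k(\zeta)=\sum_{j\ge1}k_j\zeta^j$ maps the unit disc into $\B^N$, then Parseval's identity gives
\begin{equation}\label{parseval}
\sum_{j\ge1}|k_j|^2\le1 .
\end{equation}
By invariance we obtain the Schwarz lemma: if $f$ maps a slice $\Sigma$ holomorphically into $\B^N$, then
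\begin{equation}\label{schwarz}
\|df_x(e)\|_{f(x)}\le\|e\|_x\qquad\text{for all $x\in\Sigma$ and all $e$ tangent to $\Sigma$}.
\end{equation}

\begin{Def}
Let $f$ be a holomorphic mapping from an open subset of $\B^n$ to $\B^N$. Its {\em least stretching} is the continuous function
\[
\mu_f(x)=\min_{v\ne0}\frac{\|df_x(v)\|^2_{f(x)}}{\|v\|_x^2}.
\]
\end{Def}

From now on $n\ge2$, except in Section~\ref{s:min}, where $n=1$ is allowed. We set
\[
\rho(z,w)=\Im w-|z|^2,\qquad \U^n=\{(z,w)\in\C^{n-1}\times\C:\ \rho>0\},
\]
so that $\H^{n-1}=\de\U^n$. The Cayley transform $\mathcal C(z,w)=(2z,\,w-i)/(w+i)$ maps $\U^n$ onto $\B^n$, and
\begin{equation}\label{cayley}
1-|\mathcal C(z,w)|^2=\frac{4\rho}{|w+i|^2}\le4\rho .
\end{equation}
It is projective, so we may speak of slices, least stretching and linear mappings in either model. The metric of $\U^n$ is the complex Hessian of $-\log\rho$. For $p=(z_0,w_0)\in\H^{n-1}$ and $r>0$ we have the automorphisms
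\[
\tau_p(z,w)=(z+z_0,\ w+w_0+2i\langle z,z_0\rangle),\qquad \delta_r(z,w)=(rz,r^2w).
\]
They satisfy $\rho\circ\tau_p=\rho$ and $\rho\circ\delta_r=r^2\rho$, and on $\H^{n-1}$ the mappings $\tau_p$ are the left translations of the group. The vector fields \eqref{Lk} annihilate $\rho$, and
\[
L_k(u\circ\tau_p\circ\delta_r)=r\,(L_ku)\circ\tau_p\circ\delta_r .
\]
For $\xi\in\C^{n-1}$ we put $L_\xi=\sum\xi_kL_k$. A piecewise smooth curve $\gamma=(z,w)$ in $\H^{n-1}$ is {\em horizontal} if $\dot w=2i\langle\dot z,z\rangle$.

\begin{Def}
A continuous function $u$ on an open set $M\subset\H^{n-1}$ is {\em CR} if $\bar L_ku=0$ for all $k$, in the sense of distributions. It is {\em of class $C^1_H$} if in addition the distributions $L_ku$ are continuous functions.
\end{Def}

Averaging the translates $u\circ\tau_p$ with smooth kernels, one sees that a CR function of class $C^1_H$ satisfies
\begin{equation}\label{chain}
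\frac{d}{dt}\,u(\gamma(t))=(L_{\dot z(t)}u)(\gamma(t))
\end{equation}
along every horizontal curve in $M$.

We will use the extension theorem of H. Lewy, see \cite[Chapter~14]{Bog}: {\em if $u$ is a continuous CR function on $M$, then every point of $M$ is the centre of a Euclidean ball $V$ such that $u$ extends continuously to $V\cap\overline{\U^n}$ and holomorphically to $V\cap\U^n$.} The extension is denoted by the same letter. It is unique, by the next remark.

\begin{Rem}\label{unique}
Let $u$ be real analytic in $V\cap\U^n$ and holomorphic in $w$. If $u$ tends to zero at all points of a nonempty open subset of $V\cap\H^{n-1}$, then $u\equiv0$. Indeed, Schwarz reflection in $w$ shows that $u$ vanishes on an open set. Together with Lewy's theorem, this implies that a continuous CR function on a connected $M$ vanishes identically if it vanishes on a nonempty open subset.
\end{Rem}

\begin{Prp}\label{holder}
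Every CR function of class $C^\alpha$ with $\alpha>1/2$ is of class $C^1_H$.
\end{Prp}

\begin{proof}
We may assume that $\alpha<1$ and work near the origin, with the extension of $u$. For small $z$, the function $\zeta\mapsto u(z,\zeta+i|z|^2)$ is holomorphic and bounded on a fixed upper half disc and $\alpha$-H\"older on its diameter, uniformly in $z$. We subtract its value at $\Re\zeta$ and apply Cauchy's formula for the derivative. Near the origin this gives
\[
|\de_wu|\le C+C\int_\R\frac{|t|^\alpha}{t^2+\rho^2}\,dt\le C\rho^{\alpha-1}.
\]
For $|\xi|=1$ we have
\begin{equation}\label{disc}
\rho\big(z+\zeta\xi,\ w+2i\zeta\langle\xi,z\rangle\big)=\rho(z,w)-|\zeta|^2 .
\end{equation}
Cauchy's estimate on the disc $|\zeta|^2\le\rho(z,w)/2$ therefore yields
\[
|\de_wL_\xi u|=|L_\xi\de_wu|\le C\rho^{\alpha-3/2}.
\]
The functions $u_s(z,w)=u(z,w+is)$, $s>0$, are smooth and CR near the origin of $\H^{n-1}$. Since $\alpha-3/2>-1$, the last estimate shows that $L_\xi u_s$ converges uniformly as $s\to0$. As $u_s\to u$ uniformly, the limit is $L_\xi u$.
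\end{proof}

\section{A differentiation of the contact equation by blow-up}

In this section $f=(F,G):M\to\H^{N-1}$ is a CR mapping of class $C^1_H$, where $F$ has values in $\C^{N-1}$. There is no restriction on $N$. For $p\in M$ we consider the complex linear mapping
\[
A(p):\C^{n-1}\to\C^{N-1},\qquad A(p)\xi=L_\xi F(p).
\]
Differentiating $\Im G=|F|^2$ along horizontal curves, we find that the complex linear forms $L_\xi G$ and $2i\langle L_\xi F,F\rangle$ of the variable $\xi$ have the same imaginary part. Hence they coincide, that is, \eqref{contact} holds. We fix $p_0\in M$ and extend $f$ holomorphically to one side near $p_0$.

\begin{Def}
For $p\in M$ and $r>0$, the {\em rescaled mapping} is
\[
f_{p,r}=(F_{p,r},G_{p,r})=\delta_{1/r}\circ\tau_{f(p)}^{-1}\circ f\circ\tau_p\circ\delta_r .
\]
\end{Def}

Any compact subset of $\overline{\U^n}$ lies in the domain of $f_{p,r}$ when $(p,r)$ is close to $(p_0,0)$. On the boundary, $f_{p,r}$ is again a CR mapping of class $C^1_H$ into $\H^{N-1}$, so it satisfies \eqref{contact}. Moreover $f_{p,r}(0)=0$, and the horizontal differential of $F_{p,r}$ is $A_{p,r}=A\circ\tau_p\circ\delta_r$.

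\begin{Lmm}\label{blowup}
There is $\lambda=\lambda(p_0)\ge0$ such that $|A(p_0)\xi|^2=\lambda|\xi|^2$ for all $\xi$. As $(p,r)\to(p_0,0)$, we have
\begin{equation}\label{limit}
f_{p,r}(z,w)\to(A(p_0)z,\ \lambda w)
\end{equation}
uniformly on compact subsets of $\overline{\U^n}$.
\end{Lmm}

\begin{proof}
Set $A_0=A(p_0)$. Consider the horizontal curves $\gamma=(z,w)$ that start at the origin and satisfy $\int|\dot z|\le R$. They stay in a fixed compact set, on which $A_{p,r}\to A_0$ uniformly. By \eqref{chain} and \eqref{contact},
\begin{align}
F_{p,r}(\gamma(t))&=\int_0^tA_{p,r}(\gamma)\dot z\ \longrightarrow\ A_0z(t),\label{limF}\\
G_{p,r}(\gamma(t))&=2i\int_0^t\big\langle A_{p,r}(\gamma)\dot z,\,F_{p,r}(\gamma)\big\rangle\ \longrightarrow\ 2i\int_0^t\langle A_0\dot z,A_0z\rangle,\label{limG}
\end{align}
uniformly with respect to $t$ and to the curve.

We apply this to the horizontal lift of the circle $z(t)=(e^{it}-1)\xi$, $0\le t\le2\pi$. The oriented integrals on this circle are
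\[
2i\int_0^{2\pi}\langle\dot z,z\rangle=-4\pi|\xi|^2,\qquad 2i\int_0^{2\pi}\langle A_0\dot z,A_0z\rangle=-4\pi|A_0\xi|^2 .
\]
Thus the lift ends at $(0,-4\pi|\xi|^2)$, and \eqref{limG} becomes
\[
G_{p,r}(0,-4\pi|\xi|^2)\to-4\pi|A_0\xi|^2 .
\]
The left hand side depends on $\xi$ only through $|\xi|$. This proves the first claim. By polarization $\langle A_0\xi,A_0\xi'\rangle=\lambda\langle\xi,\xi'\rangle$, so the limit in \eqref{limG} equals $\lambda w(t)$.

Every point of $\H^{n-1}$ is reached from the origin by the lift of a circle, run in one of the two directions, followed by the lift of a segment. The total length is locally bounded. Hence \eqref{limit} holds uniformly on compact subsets of $\H^{n-1}$. Finally, for fixed $w$ with $\Im w>0$, the set $\{(z,w):|z|^2\le\Im w\}$ is a ball of $\C^{n-1}$ whose boundary lies in $\H^{n-1}$. The maximum principle on these balls extends the uniform convergence to compact subsets of $\overline{\U^n}$.
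\end{proof}

The function $\lambda$ is continuous on $M$. If it vanishes identically, then $f$ is locally constant, by \eqref{contact} and \eqref{chain}. Near the other points the next statement applies.

\begin{Teo}\label{asymptotic}
If $\lambda(p_0)>0$, then there are a Euclidean ball $V$ centred at $p_0$ and a constant $C$ such that
\begin{enumerate}
\item $0<\rho\circ f\le C\rho$ on $V\cap\U^n$, so that $f(V\cap\U^n)\subset\U^N$;
\item $\mu_f\ge1/2$ on $V\cap\U^n$, so that $df$ is injective there;
\item $\mu_f(q)\to1$ as $q$ tends to any point of $V\cap\H^{n-1}$.
\end{enumerate}
\end{Teo}

\begin{proof}
Given $q=(z,w)\in\U^n$, put $r=\sqrt{\rho(q)}$ and $p=(z,w-ir^2)\in\H^{n-1}$. Then $q=\tau_p\delta_r(0,i)$, and $(p,r)\to(p_0,0)$ as $q\to p_0$. By Lemma~\ref{blowup},
\[
\frac{\rho(f(q))}{\rho(q)}=\rho\big(f_{p,r}(0,i)\big)\to\lambda(p_0).
\]
The limit mapping in \eqref{limit} is an isometric embedding of $\U^n$ into $\U^N$, since it multiplies $\rho$ by $\lambda(p_0)$. The holomorphic mappings $f_{p,r}$ converge to it near $(0,i)$ together with their derivatives. Therefore
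\[
\mu_f(q)=\mu_{f_{p,r}}(0,i)\to1 .
\]
These two limits give (1) and (2). If $V$ is small, then $\lambda>0$ on $V\cap\H^{n-1}$, and the same argument at each of these points gives (3).
\end{proof}

\section{A minimum principle}\label{s:min}

We denote by $d^2f_x$ the symmetric bilinear mapping of the second complex derivatives of $f$ at $x$. We are interested in pairs of vectors $e,v$ such that
\begin{equation}\label{tangent}
d^2f_x(e,v)\in df_x(\C^n).
\end{equation}
By the chain rule, this condition is invariant under holomorphic changes of coordinates in the source. It is also invariant under projective transformations $\psi$ of the target, because $d^2\psi(X,Y)$ is a linear combination of $d\psi(X)$ and $d\psi(Y)$.

\begin{Lmm}\label{nomax}
Let $f$ be holomorphic near $a\in\B^n$, with values in $\B^N$ and with $df_a$ injective. Let $v$ be a vector at which the minimum defining $\mu_f(a)$ is attained. Suppose that $e\ne0$ satisfies \eqref{tangent} at $a$ and that $\|df_a(e)\|_{f(a)}\le\|e\|_a$. If $\chi$ is smooth and strictly plurisubharmonic, then the restriction of
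\[
-\log\mu_f+\chi
\]
to the complex line $a+\C e$ does not have a local maximum at $a$.
\end{Lmm}

\begin{proof}
Composing with automorphisms, we may assume that $a=0$, $f(0)=0$ and $|v|=1$. Put $T=df_0$ and $\mu=\mu_f(0)$. Then $T^*Tv=\mu v$. Moreover $|Te|\le|e|$, and in particular $\mu\le1$. By \eqref{tangent} there is $y\in\C^n$ with
\[
Ty+d^2f_0(e,v)=0 .
\]
We test the least stretching at the point $\zeta e$ with the vector $v+\zeta y$. By the choice of $y$, its image is
\[
W(\zeta)=df_{\zeta e}(v+\zeta y)=Tv+O(\zeta^2).
\]
The smooth function
\[
\Phi(\zeta)=\log\|v+\zeta y\|^2_{\zeta e}-\log\|W(\zeta)\|^2_{f(\zeta e)}
\]
satisfies $\Phi(\zeta)\le-\log\mu_f(\zeta e)$, with equality at $\zeta=0$. From \eqref{metric} we have
\[
\log\|X\|_x^2=\log|X|^2+|x|^2+\frac{|\langle X,x\rangle|^2}{|X|^2}+O(|x|^4).
\]
Since $f(\zeta e)=\zeta\,Te+O(\zeta^2)$ and $\langle Tv,Te\rangle=\mu\langle v,e\rangle$, it follows that
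\begin{align*}
\log\|v+\zeta y\|^2_{\zeta e}&=\log|v+\zeta y|^2+|\zeta|^2\big(|e|^2+|\langle v,e\rangle|^2\big)+O(|\zeta|^3),\\
\log\|W(\zeta)\|^2_{f(\zeta e)}&=\log|W(\zeta)|^2+|\zeta|^2\big(|Te|^2+\mu|\langle v,e\rangle|^2\big)+O(|\zeta|^3).
\end{align*}
The function $\log|v+\zeta y|^2$ is subharmonic. The Laplacian of $\log|W|^2$ vanishes at the origin, because $W$ is holomorphic and $W'(0)=0$. We conclude that
\begin{equation}\label{laplace}
\frac{\de^2\Phi}{\de\zeta\,\de\bar\zeta}(0)\ \ge\ |e|^2-|Te|^2+(1-\mu)|\langle v,e\rangle|^2\ \ge\ 0 .
\end{equation}
Hence $\Phi(\zeta)+\chi(\zeta e)$ has positive Laplacian at the origin and cannot have a local maximum there. The same is then true of the larger function $-\log\mu_f(\zeta e)+\chi(\zeta e)$, which takes the same value at the origin.
\end{proof}

\begin{Teo}\label{minimum}
Let $\Sigma\subset\B^n$ be a slice with tangent space $E$, and let $f$ be holomorphic on an open subset of $\B^n$ containing $\Sigma$, with values in $\B^N$. Let $O$ be a relatively open subset of $\Sigma$ on which $df$ is injective, and assume that
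\begin{equation}\label{star}
\text{for all $x\in O$ and $v\in\C^n$, some $e\in E\setminus\{0\}$ satisfies \eqref{tangent}.}
\end{equation}
Let $\ell$ be a real affine function such that $\limsup\,(-\log\mu_f-\ell)\le0$ at every point of $\overline O\setminus O$, the limit being taken from within $O$. Then $-\log\mu_f\le\ell$ on $O$.

Condition \eqref{star} always holds when $\dim E>N-n$.
\end{Teo}

\begin{proof}
Suppose that $-\log\mu_f-\ell$ is positive somewhere in $O$. For small $\ep>0$, the function $-\log\mu_f-\ell+\ep|x|^2$ then attains its maximum over $O$ at some point $a\in O$. We take a least stretched vector $v$ at $a$ and the vector $e$ given by \eqref{star}. Since $e$ is tangent to $\Sigma$, it satisfies \eqref{schwarz}. This contradicts Lemma~\ref{nomax} with $\chi=\ep|x|^2-\ell$.

For the last assertion, observe that $e\mapsto d^2f_x(e,v)$ induces a linear mapping from $E$ to $\C^N/df_x(\C^n)$, and that the latter space has dimension $N-n$.
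\end{proof}

The next lemma is the equality case of the Schwarz lemma, in the local form that we need.

\begin{Lmm}\label{equality}
Let $\Omega\subset\B^n$ be open and connected, let $f:\Omega\to\B^N$ be holomorphic and let $a\in\Omega$. Suppose that, for all $e$ in a nonempty open subset of $\C^n$, the slice $(a+\C e)\cap\B^n$ lies in $\Omega$ and $\|df_a(e)\|_{f(a)}\ge\|e\|_a$. Then $f$ is the restriction of a linear mapping.
\end{Lmm}

\begin{proof}
We may assume that $a=0$ and $f(0)=0$. Let $f=\sum_{j\ge1}f_j$ be the expansion into homogeneous polynomials. We apply \eqref{parseval} to $\zeta\mapsto f(\zeta e/|e|)$, obtaining $|f_1(e)|=|e|$ and $f_j(e)=0$ for $j\ge2$. These polynomial identities hold on an open set, hence everywhere. Thus $f=f_1$ is a linear isometry of $\C^n$ into $\C^N$.
\end{proof}

\section{The case $N\le 2n-2$}

\begin{proof}[Proof of Theorem~\ref{local}]
Since $f$ is not constant, there is a point where $\lambda>0$. After a translation, this point is the origin. Let $V$ be given by Theorem~\ref{asymptotic}. For small $\ep>0$, the closure of the slice
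\[
\Sigma=\{(z,i\ep):\ |z|^2<\ep\}\subset\U^n
\]
is contained in $V$. Then $df$ is injective on $\Sigma$, and $\mu_f\to1$ at the boundary of $\Sigma$. We have $\dim\Sigma=n-1>N-n$. Hence Theorem~\ref{minimum}, transferred by the Cayley transform and applied with $O=\Sigma$ and $\ell=0$, gives $\mu_f\ge1$ on $\Sigma$.

Let $a=(0,i\ep)$. The one dimensional slices through $a$ that are almost tangent to $\Sigma$ are contained in $V$. By Lemma~\ref{equality}, $f$ agrees with a linear mapping on $V\cap\U^n$, hence also on $V\cap\H^{n-1}$. If the target is viewed as a ball, this linear mapping is holomorphic in a neighbourhood of $\overline{\U^n}$. By Remark~\ref{unique}, it agrees with $f$ on all of $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Near the given point, the boundary values of $f$ form a CR mapping of class $C^\alpha$ into the sphere. After rotations and Cayley transforms, we obtain a CR mapping from a connected open subset of $\H^{n-1}$ to $\H^{N-1}$. It is of class $C^1_H$ by Proposition~\ref{holder}, and it is not constant by Remark~\ref{unique}. Theorem~\ref{local} and Remark~\ref{unique} show that $f$ is linear.
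\end{proof}

\section{The case $N=2n-1$}

We now assume that $f$ is as in Theorem~\ref{main}, with $N=2n-1$. As in the previous proof, its boundary values are of class $C^1_H$ on an open set, and $\lambda>0$ at some point of this set. We use the unbounded model for the source and the ball for the target. Thus $f:\U^n\to\B^N$, and the chosen boundary point is the origin.

\begin{Lmm}\label{rate}
Near the origin we have $1-|f|^2\le C\rho$ and $1-\mu_f\le C\rho$.
\end{Lmm}

\begin{proof}
The first inequality follows from Theorem~\ref{asymptotic} and \eqref{cayley}. For the second one, we view the source as $\B^n$. There is $t>0$ such that, for all $p\in\de\B^n$ close to the chosen point, the closure of the cap
\[
O_p=\{x\in\B^n:\ \Re\langle x,p\rangle>1-t\}
\]
lies in the neighbourhood given by Theorem~\ref{asymptotic}. Let $\ell(x)=t^{-1}(1-\Re\langle x,p\rangle)\log2$. On the flat part of $\de O_p$ we have $-\log\mu_f\le\log 2=\ell$. At the spherical part we have $-\log\mu_f\to0\le\ell$. Since $n>N-n$, Theorem~\ref{minimum} applies with $\Sigma=\B^n$ and $O=O_p$. For $1-t<s<1$ it gives
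\[
1-\mu_f(sp)\le-\log\mu_f(sp)\le t^{-1}(1-s)\log2 .
\]
By \eqref{cayley}, this proves the claim.
\end{proof}

\begin{Lmm}\label{second}
For every unit vector $\xi\in\C^{n-1}$ and every $q\in\U^n$ near the origin, we can write $L_\xi^2f(q)=S_\xi+c\,L_\xi f(q)$ with $c\in\C$ and
\[
|L_\xi f(q)|+|S_\xi|\le C,\qquad |\langle L_\xi f(q),f(q)\rangle|+|\langle S_\xi,f(q)\rangle|\le C\sqrt{\rho(q)} .
\]
\end{Lmm}

\begin{proof}
Let $q=(z,w)$, $r=\sqrt{\rho(q)}$, $b=f(q)$ and $s=\sqrt{1-|b|^2}$. By \eqref{disc}, the mapping $\zeta\mapsto(z+r\zeta\xi,\,w+2ir\zeta\langle\xi,z\rangle)$ is an isometry of the unit disc onto a slice. Its composition with $f$ is
\[
g(\zeta)=b+r\zeta\,L_\xi f(q)+\tfrac12r^2\zeta^2L_\xi^2f(q)+\cdots .
\]
The standard automorphism of $\B^N$ that exchanges $0$ and $b$ is
\[
\varphi_b(x)=b+\frac{\Lambda x}{1-\langle x,b\rangle},\qquad\Lambda=-s^2P-s(I-P),
\]
where $P$ is the orthogonal projection onto $\C b$. Note that $|\Lambda x|\le s|x|$ and $|\langle\Lambda x,b\rangle|\le s^2|x|$. Write $g=\varphi_b\circ k$, with $k(\zeta)=k_1\zeta+k_2\zeta^2+\cdots$. Then $|k_1|^2\ge\mu_f(q)$, so \eqref{parseval} gives $|k_1|\le1$ and $|k_2|^2\le1-\mu_f(q)$. Comparing coefficients, we get
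\[
L_\xi f(q)=r^{-1}\Lambda k_1,\qquad L_\xi^2f(q)=2r^{-2}\Lambda k_2+2r^{-1}\langle k_1,b\rangle\,L_\xi f(q).
\]
We set $S_\xi=2r^{-2}\Lambda k_2$. Since $s\le Cr$ and $|k_2|\le Cr$ by Lemma~\ref{rate}, the estimates follow.
\end{proof}

Given unit vectors $\xi_1,\dots,\xi_{n-1}\in\C^{n-1}$, we define $\nu:\U^n\to\C^N$ and $\Pi:\U^n\to\C$ by
\begin{equation}\label{nu}
\nu\cdot X=\det\big(X,\ L_1f,\dots,L_{n-1}f,\ L_{\xi_1}^2f,\dots,L_{\xi_{n-1}}^2f\big),\qquad\Pi=\nu\cdot f,
\end{equation}
where $X\in\C^N$ is arbitrary. Both are polynomials in $\bar z$ with holomorphic coefficients. Replacing $\bar z$ by an independent variable $\eta\in\C^{n-1}$, we obtain holomorphic functions $\nu(z,w,\eta)$ and $\Pi(z,w,\eta)$ on $\U^n\times\C^{n-1}$. A holomorphic identity that holds for $\eta=\bar z$ holds for all $\eta$. In these variables $L_k$ becomes $\de_{z_k}+2i\eta_k\de_w$, and these vectors span the hyperplane
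\[
E_\eta=\{(\xi,\,2i\,\eta\cdot\xi):\ \xi\in\C^{n-1}\}.
\]

\begin{Lmm}\label{degenerate}
If $\nu\equiv0$ for every choice of $\xi_1,\dots,\xi_{n-1}$, then $f$ is linear.
\end{Lmm}

\begin{proof}
Let $V$ be given by Theorem~\ref{asymptotic} and let $a=(0,i\ep)$, with $\ep>0$ small. For all small $\eta$, the closure of the slice $\Sigma=(a+E_\eta)\cap\U^n$ lies in $V$. At each $q\in\Sigma$ the differential is injective and $\nu(q,\eta)=0$ for every choice of the $\xi_j$. Hence the vectors $d^2f_q(X,X)$, with $X\in E_\eta$, span a space of dimension at most $n-2$ modulo $df_q(E_\eta)$. By polarization, this space contains the classes of all $d^2f_q(e,v)$ with $e,v\in E_\eta$. Since $\dim E_\eta=n-1$, for every $v\in E_\eta$ there is $e\in E_\eta\setminus\{0\}$ with $d^2f_q(e,v)\in df_q(E_\eta)$.

This is condition \eqref{star} for the restriction $f|_\Sigma$, regarded as a mapping defined on $\B^{n-1}$. Its least stretching is at least $\mu_f$, which tends to $1$ at the boundary of $\Sigma$. Theorem~\ref{minimum} yields $\|df_a(e)\|_{f(a)}\ge\|e\|_a$ for all $e\in E_\eta$. The union of these hyperplanes has nonempty interior, so Lemma~\ref{equality} applies.
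\end{proof}

In the remaining case we fix the vectors $\xi_j$ so that $\nu\not\equiv0$. The next lemma is the reflection identity.

\begin{Lmm}\label{reflection}
Near the origin, $\nu$ and $\Pi$ are bounded and
\begin{equation}\label{refl}
\nu=\Pi\,\bar f+R,\qquad\text{where $R\to0$ uniformly as $\rho\to0$}.
\end{equation}
Moreover $\Pi\not\equiv0$.
\end{Lmm}

\begin{proof}
The determinant in \eqref{nu} does not change if each $L_{\xi_j}^2f$ is replaced by $S_{\xi_j}$. By Lemma~\ref{second}, its last $N-1$ columns are then bounded, hence so are $\nu$ and $\Pi$. Consider a sequence that tends to a boundary point $p$ near the origin and along which these columns converge, say to $Y_1,\dots,Y_{N-1}$. Let $\nu_\infty$ be the limit of $\nu$. We have $\nu_\infty\cdot Y_j=0$, and Lemma~\ref{second} gives $\bar f(p)\cdot Y_j=0$. If the $Y_j$ are dependent, then $\nu_\infty=0$. Otherwise $\nu_\infty$ is a multiple of the unit vector $\bar f(p)$. In both cases $\nu_\infty=(\nu_\infty\cdot f(p))\bar f(p)$. By compactness, this proves \eqref{refl}. If $\Pi\equiv0$, then \eqref{refl} and Remark~\ref{unique} give $\nu\equiv0$, which we have excluded.
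\end{proof}

Formally $\nu/\Pi=\bar f$ on the boundary, and $L_k\bar f=0$. We have no control on the derivatives of $\nu$ and $\Pi$ at the boundary, but the conclusion of this formal computation is correct.

\begin{Lmm}\label{diff}
We have $\Pi\,L_k\nu=\nu\,L_k\Pi$ on $\U^n$ for $k=1,\dots,n-1$.
\end{Lmm}

\begin{proof}
For $h>0$ and $\xi\in\C^{n-1}$ let
\[
T_h^\xi(z,w)=\big(z+h\xi,\ w+2ih\langle\xi,z\rangle+ih^2|\xi|^2\big).
\]
This is the flow of $L_\xi+\overline{L_\xi}$. It preserves $\rho$, and its orbits in $\H^{n-1}$ are horizontal. Let $\xi$ be the $k$-th vector of the canonical basis, and write $u'=u\circ T_h^\xi$ and $u''=u\circ T_h^{i\xi}$. For smooth $u$, the rescaled increments
\[
\Delta_hu=\frac{(u'-u)-i(u''-u)}{2h}
\]
converge to $L_ku$ as $h\to0$. On the boundary near the origin, \eqref{chain} and the continuity of $L_kf$ give $f'-f=hL_kf+o(h)$ and $f''-f=ihL_kf+o(h)$ uniformly. Hence
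\begin{equation}\label{omega}
|\Delta_h\bar f|\le\omega(h)\quad\text{there},\qquad\text{with }\omega(h)\to0 .
\end{equation}

We introduce
\[
\Theta_h=\frac{\Pi''(\Pi\nu'-\Pi'\nu)-i\,\Pi'(\Pi\nu''-\Pi''\nu)}{2h},
\]
which converges pointwise in $\U^n$ to $\Pi(\Pi L_k\nu-\nu L_k\Pi)$. Fix a small $z$ and restrict $\Theta_h$ to the points $(z,\zeta+i|z|^2)$, where $\zeta$ ranges in a small half disc $D=\{|\zeta|<c,\ \Im\zeta>0\}$. For each small $h$ we obtain a bounded holomorphic function of $\zeta$. By \eqref{refl},
\[
\Theta_h=\Pi\,\Pi'\,\Pi''\,\Delta_h\bar f+O\big(h^{-1}(|R|+|R'|+|R''|)\big).
\]
Thus \eqref{omega} shows that $\limsup|\Theta_h|\le C\omega(h)$ at each point of the diameter of $D$.

On the other hand, Cauchy's estimates for the bounded mapping $f$ give $|\nabla\nu|+|\nabla\Pi|\le C\rho^{-K}$ near the origin, for some integer $K$. Since the flows preserve $\rho$, we deduce that $|\Theta_h|\le C(\Im\zeta)^{-K}$, uniformly in $h$. On the arc of $\de D$ we have $|c^2-\zeta^2|=2c\Im\zeta$. Therefore the functions $(c^2-\zeta^2)^K\Theta_h$ are uniformly bounded on the arc, while their upper limits on the diameter are at most $C\omega(h)$. By the two constants theorem, they tend to zero at every point of $D$.

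We have proved that $\Pi(\Pi L_k\nu-\nu L_k\Pi)$ vanishes on an open set. Both factors are real analytic and $\Pi\not\equiv0$, so the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
By Lemma~\ref{degenerate} we may assume that $\nu\not\equiv0$. Choose a point $(z^0,w^0,\eta^0)$ at which $\Pi\ne0$. By Lemma~\ref{diff}, near this point $\nu/\Pi$ is annihilated by all the vector fields $\de_{z_k}+2i\eta_k\de_w$. Hence there is a holomorphic mapping $\gamma$, defined near $(\eta^0,\,w^0-2i\eta^0\cdot z^0)\in\C^n$, such that
\begin{equation}\label{gamma}
\frac{\nu(z,w,\eta)}{\Pi(z,w,\eta)}=\gamma(\eta,\ w-2i\,\eta\cdot z).
\end{equation}
The left hand side is rational in $\eta$. Thus, for every $z$ close to $z^0$, the mapping $\gamma$ is rational on all nearby affine hyperplanes parallel to $\{(\eta,-2i\eta\cdot z):\eta\in\C^{n-1}\}$. Two different values of $z$ give two subspaces that together span $\C^n$. We can therefore choose linear coordinates in which $\gamma$ is rational in each variable separately. A holomorphic function on a polydisc with this property is rational, \cite[Chapter~IX]{BM}. So $\gamma=P/Q$, where $P$ is a polynomial mapping and $Q$ is a nonzero polynomial.

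By analytic continuation of \eqref{gamma}, we have $Q\nu=P\,\Pi$ on $\U^n\times\C^{n-1}$, with $P$ and $Q$ evaluated at $(\eta,w-2i\eta\cdot z)$. We set $\eta=\bar z$ and observe that $w-2i|z|^2=\bar w$ on $\H^{n-1}$. In view of \eqref{refl}, the product
\[
\Pi\,\big(Q(\bar z,\bar w)\,\bar f-P(\bar z,\bar w)\big)
\]
tends to zero at the boundary, near the origin. The second factor is continuous up to the boundary. If it did not vanish at one of these boundary points, then $\Pi$ would tend to zero on an open piece of $\H^{n-1}$. This is impossible, by Remark~\ref{unique} and Lemma~\ref{reflection}. Hence the second factor vanishes on the boundary near the origin. Its conjugate is holomorphic, so it vanishes on $\U^n$, and $f$ is rational.

A rational proper mapping between balls extends holomorphically to a neighbourhood of the closed ball, \cite{CS90}. The classifications of \cite{HJ} and \cite{Far82}, stated in the introduction, now apply.
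\end{proof}

\subsection{Asymptotically isometric mappings}
The results of Section~\ref{s:min} do not involve boundary values. They give the following statement, in which no extension to the sphere is assumed.

\begin{Teo}\label{asiso}
Let $f:\B^n\to\B^N$ be holomorphic and suppose that $\mu_f(x)\to1$ as $|x|\to1$. If $N\le2n-2$, or if $N=2n-1$ and $f$ is an immersion, then $f$ is linear.
\end{Teo}

\begin{proof}
In the first case let $\Sigma$ be a slice of dimension $n-1$, so close to the sphere that $\mu_f>0$ on it. In the second case let $\Sigma=\B^n$. Theorem~\ref{minimum} gives $\mu_f\ge1$ on $\Sigma$, and we conclude by Lemma~\ref{equality}.
\end{proof}

\begin{Rem}
The restrictions on $N$ in Theorem~\ref{asiso} are sharp. By Theorem~\ref{asymptotic}, the least stretching of the Whitney mapping \eqref{whitney} tends to $1$ at the sphere; its differential fails to be injective at the origin. For $0<\theta<\pi/2$, the well known mapping
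\[
x\longmapsto(x_1,\dots,x_{n-1},\ x_n\cos\theta,\ x_nx_1\sin\theta,\dots,x_nx_n\sin\theta)
\]
is a nonlinear proper immersion of $\B^n$ into $\B^{2n}$, whose least stretching also tends to $1$.
\end{Rem}

\end{document}
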